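\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[a4paper, margin=0.9in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
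\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Selmer groups and $p$-adic heights]{On Selmer groups and $p$-adic heights\\ over cyclotomic towers of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the Selmer group of an abelian variety over a global function field is cotorsion over the Carlitz--Hayes and Drinfeld modular towers at any place of ordinary reduction, and that almost all of its twisted central $L$-values in such a tower are non-zero. To do this we determine all linear relations between canonical $p$-adic heights. This also proves the analogue of Schneider's non-degeneracy conjecture for a generic $\ZZ_p$-extension.
\end{abstract}

\maketitle

\section{Introduction}

Fix a global function field $k$ of characteristic $p$ and a place $v$ of $k$. The role of the cyclotomic $\ZZ_p$-extension of a number field is played over $k$ by the Carlitz--Hayes cyclotomic extensions and the Drinfeld modular towers $K/k$ at $v$. These have Galois group $\ZZ_p^\NN\times G$ with $G$ finite, and so their Iwasawa algebras are not Noetherian. For the multiplicative group, Iwasawa theory over such towers is now well developed. Main conjectures are proved in \cite{abbl} and \cite{bp}, and Burns, Daoud and Liang \cite{bdl} show that the underlying modules are finitely presented and torsion, and describe their structure.

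Much less is known for an abelian variety $A$ over $k$ that is ordinary at $v$. Over number fields there are three basic expectations: that the cyclotomic Selmer group is cotorsion (Mazur \cite{mazur}), that almost all cyclotomic twists of the $L$-function are non-zero at the centre, and that the $p$-adic height is non-degenerate (Schneider \cite{schneider}). For elliptic curves over $\QQ$ the first two are theorems of Kato \cite{kato} and Rohrlich \cite{rohrlich}. Over $k$, the Selmer group is known to be cotorsion over $\ZZ_p^d$-extensions that contain the constant $\ZZ_p$-extension and ramify only at ordinary places (Ochiai and Trihan \cite{ot}, Tan \cite{tan2}), but $K$ does not contain the constant $\ZZ_p$-extension. Control theorems such as that of \cite{tan1} give results when the Selmer group over $k$ is finite. In general, however, it was not known that the pro-characteristic ideals of Bandini, Bars and Longhi \cite{bbl}, or the $p$-adic $L$-functions studied by Tan \cite{tan3} and by Tan, Trihan and Tsoi \cite{ttt}, are non-zero along $K/k$. On heights, the closest earlier work is that of Papanikolas \cite{pap1, pap2}, who relates the Mazur--Tate pairing to universal norms from Carlitz towers and, for elliptic curves, gives sufficient conditions for non-degeneracy. On twists, equidistribution theorems such as that of Sawin \cite{sawin} apply only as the constant field grows.

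In this article we prove analogues of all three statements. The constant field is fixed, $p$ is any prime and $A$ has any dimension, and we make no assumption on Tate--Shafarevich groups, on endomorphisms or on the reduction of $A$ away from $v$. We first show that, if $A$ has good ordinary reduction at $v$, then the only linear relations between canonical heights are those forced by symmetry and by the Rosati involution (see Theorem \ref{height theorem}). In particular, the $p$-adic regulator of $A$ is non-zero for a generic $\ZZ_p$-extension of $k$ in $K$ (see Corollary \ref{schneider cor}).

We then allow multiplicative and potentially ordinary reduction as well, and prove that a single non-zero divisor of $\ZZ_p[[\Gal(K/k)]]$ annihilates the $p$-primary Selmer group of $A$ over $K$ and over every intermediate field (see Theorem \ref{main result}). It follows that, among the characters $\chi$ of the $n$-th layer of $K/k$, the proportion with $L(A,\chi,1)=0$ is $O(1/n)$. It also follows that, in a generic $\ZZ_p$-extension of $k$ in $K$, only finitely many of these values vanish and the rank of $A$ is bounded (see Corollary \ref{main cor}).

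Our method is to write the local height at $v$ as a Serre--Tate coordinate. A relation between heights forces a combination of these coordinates to be Galois invariant, and we exclude this by a Kummer theory, modelled on that of Ribet \cite{ribet}, for the \'etale part of $A[p^\infty]$. The main external input is the minimal slope theorem of Tsuzuki \cite{tsuzuki} and D'Addezio \cite{dad}. The use of Galois conjugation to rule out relations between Serre--Tate coordinates is familiar from work of Voloch \cite{voloch} and of D'Addezio and van Hoften \cite{dvh}, and Ambrosi \cite{ambrosi} has used $F$-isocrystals to study the \'etale Kummer classes of rational points.

\section{Canonical heights in characteristic $p$}\label{height section}

We write $C$ for the smooth projective curve with function field $k$. For a field $F$ we write $F^s$ for a separable closure and set $G_F := \Gal(F^s/F)$, and we regard $G_v := G_{k_v}$ as a subgroup of $G_k$. Cohomology of group schemes is flat cohomology, and homomorphisms and cocycles on profinite groups are continuous. For an abelian group $N$ we set $\widehat N := \varprojlim_n N/p^n$ and $N_\QQ := \QQ\otimes N$.

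For an abelian variety $A$ over $k$ and a separable algebraic extension $F/k$ we write $\Sel(A/F)$ for the $p^\infty$-Selmer group. If $F/k$ is finite, we set
\[ S(A/F) := \bigl(\varprojlim_n \Sel_{p^n}(A/F)\bigr)_\QQ.\]
This is the rational Tate module of $\Sel(A/F)$. It contains $\QQ_p\otimes A(F)$ and is finite-dimensional, since $\Sel_p(A/F)$ is finite by \cite{milne1}.

\begin{definition} We say that $A$ is \textit{ordinary at $v$} if, over some finite extension of $k_v$, the identity component of the special fibre of its N\'eron model is an extension of an ordinary abelian variety by a torus.\end{definition}

In this section we fix such an $A$ and a polarisation $\lambda: A \to A^t$. We write $E$ for the semisimple algebra $\QQ_p\otimes\End_k(A)$ and $e \mapsto e^*$ for its Rosati involution. If $A$ is semistable over a finite extension $L$ of $k_v$, then the formal group $A^f$ of its N\'eron model over $L$ is of multiplicative type. Hence $A$ is an ordinary abelian variety over $k$.

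\subsection{Serre--Tate pairings and Selmer groups}\label{pairs section}

For a field $F \supseteq k$ we write $\cK_F$ for the $p$-adic completion of $(F^s)^\times$, in additive notation. Since $(F^s)^\times$ has no $p$-torsion, $\cK_F$ is torsion-free, and for $F \subseteq L\subseteq F^s$ Hilbert's Theorem 90 gives
\begin{equation}\label{K coh} H^0(G_L,\cK_F) = \widehat{L^\times} \quad\text{and}\quad H^1(G_L,\cK_F) = \varprojlim_n \mathrm{Br}(L)[p^n].\end{equation}
We set $\cK := \cK_k$. For every place $w$ the map $\cK \to \cK_{k_w}$ is injective, because $k_w/k$ is separable.

Let $\cG$ be an ordinary $p$-divisible group over $F$, with connected part $\cG^0$ and Cartier dual $\cG^t$, and let $T(\cG)$ be the Tate module of its \'etale quotient. The connecting homomorphisms
\[ T(\cG)/p^n \to H^1(F^s,\cG^0[p^n]) = \Hom(T(\cG^t),\cK_F/p^n)\]
define the \textit{Serre--Tate pairing} $T(\cG)\times T(\cG^t) \to \cK_F$. It is functorial and $G_F$-equivariant, and Cartier duality transposes it, up to sign. For $\cG = A[p^\infty]$ we denote it by
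\[ q : T \times T^t \to \cK.\]
We use $\lambda$ to regard $T$ as a sublattice of $T^t$ and set $V := T_\QQ$. For $a,b\in V$ and $e \in E$ one has
\begin{equation}\label{q sym} q(a,b) = q(b,a) \quad\text{and}\quad q(ea,b) = q(a,e^*b).\end{equation}
The second equality is functoriality. The first can be checked at a place of good ordinary reduction, where it follows from \cite[Th. 2.1]{katz}.

Let $M$ be a finite $G_F$-module killed by $p^n$, and let $A_M$ be the finite group scheme $A[p^n]\otimes M$. By a \textit{pair} over $F$ with coefficients in $M$ we mean a cocycle $\xi: G_F\to T\otimes M$ together with a homomorphism $\alpha: T^t \to \cK_F\otimes M$ such that
\begin{equation}\label{pair} g(\alpha(b)) = \alpha(gb) + q(\xi(g),gb) \quad\text{for all } g \in G_F \text{ and } b \in T^t.\end{equation}
An $A_M$-torsor $P$ and a point $s \in (P/A_M^0)(F^s)$ give a pair: one sets $\xi(g) = gs-s$ and takes $\alpha$ to be the class in $H^1(F^s,A_M^0)$ of the fibre of $P$ over $s$. Since $A_M^0(F^s) = 0$, Galois descent shows that every pair arises from a unique $(P,s)$. Hence $H^1(F,A_M)$ is the group of pairs modulo those of the form $(g\mapsto gt-t,\, q(t,-))$ with $t \in T\otimes M$.

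By passing to limits we also allow coefficients such as $\ZZ_p$ and $\QQ_p/\ZZ_p$. A pair $x = (\xi_x,\alpha_x)$ with coefficients in $\ZZ_p$ defines a class in $H^1(F,T_pA) := \varprojlim_n H^1(F,A[p^n])$, and hence an extension
\[ 0 \to A[p^\infty] \to \cE_x \to \QQ_p/\ZZ_p \to 0.\]
One has $T(\cE_x) = T\oplus \ZZ_p s_x$ with $gs_x = s_x + \xi_x(g)$, and the Serre--Tate pairing of $\cE_x$ sends $(s_x,b)$ to $\alpha_x(b)$. Endomorphisms act on pairs by the rule $e(\xi,\alpha) = (e\xi,\alpha\circ e^*)$.

\begin{lemma}\label{local lemma} Let $L$ be a finite separable extension of $k_v$.
\begin{itemize}
\item[(i)] The inertia subgroup of $G_v$ acts on $V$ through a finite quotient, and the Kummer map $A(L) \to H^1(G_L,V)$ is zero.
\item[(ii)] If $A$ is semistable over $L$, then $H^1(L,A[p]^0) \to H^1(L,A)$ has finite image.
\item[(iii)] If $V^{G_v} = 0$, then the class in $H^1(k_v,T_pA)$ of any pair of the form $(0,\alpha)$ has a non-zero multiple that comes from $A(k_v)$.
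\end{itemize}
\end{lemma}

\begin{proof} Restriction to an open subgroup is injective on $H^1(G_L,V)$, so we may assume throughout that $A$ is semistable over $L$. Then $A[p^\infty]^0$ is the generic fibre of $A^f[p^\infty]$, and so $T^t$ is unramified over $L$. Writing $\fm_L$ for the maximal ideal of the integers of $L$, Kummer theory gives exact sequences
\[ 0 \to A^f(\fm_L)/p^n \to H^1(L,A[p^n]^0) \to \Hom_{G_L}(T^t,\ZZ/p^n),\]
in which the last map is induced by the valuation. Since $A^f(\fm_L)$ has finite index in $A(L)$, claims (i) and (ii) follow.

For claim (iii) we take $L/k_v$ to be Galois. The valuation of $\alpha$ is a $G_v$-invariant linear form on $V$. It vanishes because, by claim (i), the invariants and coinvariants of $G_v$ on $V$ have the same dimension. The class therefore comes, over $L$, from a point of $A^f(\fm_L)$, and $[L:k_v]$ times the class comes from the trace of that point.\end{proof}

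\begin{definition} Let $M$ be a finite $G_k$-module of $p$-power order that is unramified outside $v$. We write $\cS_A(M)$ for the group of pairs $(\xi,\alpha)$ over $k$ with coefficients in $M$ that have both of the following properties.
\begin{itemize}
\item[(S$_1$)] The cocycle $\xi$ is identically zero on $G_v$.
\item[(S$_2$)] For every place $w \neq v$ and every homomorphism of groups $M \to \QQ_p/\ZZ_p$, the resulting class in $H^1(k_w^{\rm ur},A[p^\infty])$ has trivial image in $H^1(k_w^{\rm ur},A)$.
\end{itemize}
We extend $\cS_A$ to inverse and direct limits of such modules in the obvious way.
\end{definition}

This is a Selmer group in the style of Greenberg, with a trivialisation at $v$. Its elements are pairs, not cohomology classes.

\begin{lemma}\label{selmer lemma} Let $F/k$ be a finite abelian extension that is unramified outside $v$, with group $\Delta$.
\begin{itemize}
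\item[(i)] The functor $\cS_A$ is left exact and the group $\cS_A(\FF_p)$ is finite.
\item[(ii)] The image of the Shapiro map $\cS_A((\QQ_p/\ZZ_p)[\Delta]) \to H^1(F,A[p^\infty])$ contains $\Sel(A/F)$.
\item[(iii)] Every class in the image of $\cS_A(\ZZ_p[\Delta]) \to H^1(F,T_pA)$ comes from $A(F_w)$ at each place $w\nmid v$.
\item[(iv)] If $V^{G_v} = 0$, then $\cS_A(\ZZ_p)_\QQ = S(A/k)$.
\end{itemize}
\end{lemma}

\begin{proof} Left exactness holds because $T$ and $\cK$ are flat over $\ZZ_p$ and homomorphisms to $\QQ_p/\ZZ_p$ extend from subgroups. Recall also that, for a local field $L$, the kernel of $H^1(L,A) \to H^1(L^{\rm ur},A)$ is finite, and is zero in the case of good reduction \cite[Chap. I, Prop. 3.8]{milne2}. Let $k'/k$ be a finite Galois extension over which $A$ is semistable. The map $\cS_A(\FF_p) \to H^1(k',A[p])$ has finite kernel. By the fact just recalled and Lemma \ref{local lemma}(ii), a subgroup of finite index in its image lies in the finite group $\Sel_p(A/k')$. This proves claim (i).

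By Lemma \ref{local lemma}(i), a class in $\Sel(A/F)$ has trivial image in $H^1(G_{F_w},V/T)$ for every $w\mid v$. It is therefore represented by a pair that satisfies (S$_1$), and this pair clearly satisfies (S$_2$). This proves claim (ii).

For a class as in claim (iii), the images of its components in $H^1(F_w,A)$ form a sequence that is compatible under multiplication by $p$ and lies in a fixed finite $p$-group. They therefore vanish. Claim (iii) follows, since $A(F_w)$ is profinite and so surjects onto $\widehat{A(F_w)}$.

Finally, if $V^{G_v} = 0$, then (S$_1$) implies that $\cS_A(\ZZ_p) \to H^1(k,T_pA)$ is injective. Claim (iv) then follows from claim (iii) and Lemma \ref{local lemma}(i) and (iii).\end{proof}

\subsection{The height pairing}\label{pairing section}

In the rest of \S\ref{height section} we assume that
\[ V^{G_v} = 0.\]
By the Weil bounds, this is automatic if $A$ has potentially good reduction at $v$. We set $S := S(A/k)$ and regard its elements as pairs $x = (\xi_x,\alpha_x)$, with $\xi_x: G_k \to V$ and $\alpha_x: V \to \cK_\QQ$.

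For a finite non-empty set of places $\Sigma$ with $v \notin \Sigma$, let $K_\Sigma$ be the maximal abelian pro-$p$ extension of $k$ that is unramified outside $v$ and split completely at $\Sigma$. Set $\Gamma_\Sigma := \Gal(K_\Sigma/k)$ and $U := C\setminus(\Sigma\cup\{v\})$. Class field theory gives an exact sequence
\begin{equation}\label{cft} \ZZ_p\otimes\cO(U)^\times \to \widehat{k_v^\times} \xrightarrow{\rec_v} \Gamma_\Sigma \to \ZZ_p\otimes\mathrm{Pic}(U) \to 0.\end{equation}
Here $\widehat{k_v^\times}\cong \ZZ_p^\NN$, the first term is finitely generated and the last is finite. In particular, the homomorphisms $\Gamma_\Sigma \to \QQ_p$ separate the points of $\Gamma_{\Sigma,\QQ}$. We now fix $\Sigma$ so large that $A$ has good ordinary reduction at every point of $U$.

For $\Delta$ as in Lemma \ref{selmer lemma}, $x \in \cS_A(\ZZ_p[\Delta])$, $y \in \cS_A(\ZZ_p)$ and $g \in G_k$ we set
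\begin{equation}\label{c def} c_{x,y}(g) := \alpha_x(\xi_y(g)) + \alpha_y(\xi_x(g)) + q(\xi_x(g),\xi_y(g)) \in \cK[\Delta].\end{equation}

\begin{lemma}\label{coboundary} There exists $\gamma \in \cK[\Delta]$ such that $c_{x,y}(g) = g\gamma-\gamma$ for all $g \in G_k$.\end{lemma}

\begin{proof} Set $T_x := T[\Delta]\oplus\ZZ_p s_x$ and $T_y := T\oplus \ZZ_p s_y$, with the actions given by $\xi_x$ and $\xi_y$. For $\gamma \in \cK[\Delta]$ let $Q_\gamma: T_x\times T_y \to \cK[\Delta]$ be the pairing that extends $q$ and satisfies
\[ Q_\gamma(s_x,b) = \alpha_x(b),\quad Q_\gamma(a,s_y) = \alpha_y(a) \quad\text{and}\quad Q_\gamma(s_x,s_y) = \gamma.\]
By (\ref{q sym}) and (\ref{pair}) one has $Q_0(gs,gs') - gQ_0(s,s') = c_{x,y}(g)$ for all $s \in s_x+T[\Delta]$ and $s' \in s_y + T$. It follows that $c_{x,y}$ is a cocycle, and that $\gamma$ has the required property if and only if $Q_\gamma$ is equivariant.

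By Shapiro's Lemma and (\ref{K coh}), the class of $c_{x,y}$ lies in $\varprojlim_n\mathrm{Br}(F)[p^n]$, where it is given by the same construction applied over $F$. It is thus enough to show that it vanishes at each place $w$ of $F$. For $w \mid v$ this holds because $c_{x,y}$ is zero on $G_v$.

If $w\nmid v$, then $x$ and $y$ come from points $a$ and $b$ of $A(F_w)$, by Lemma \ref{selmer lemma}(iii). The point $\lambda(b)$ classifies an extension $J_b$ of $A$ by $\mathbb{G}_m$, and $J_b[p^\infty]$ is Cartier dual to the extension of $\QQ_p/\ZZ_p$ by $A^t[p^\infty]$ defined by $\lambda(b)$ (see \cite[\S10.2]{deligne}). We fix the sign of this classification so that the Serre--Tate pairing of $J_b[p^\infty]$ is the one given by $q$ and $\alpha_y$. By Hilbert's Theorem 90 we can lift $a$ to a point $z \in J_b(F_w)$. The $p$-divisible group of the $1$-motive $[\ZZ \xrightarrow{z} J_b]$ is ordinary, contains $J_b[p^\infty]$ and surjects onto $\cE_x$. Its Serre--Tate pairing is therefore a $G_{F_w}$-equivariant pairing of the form $Q_{\gamma(z)}$, with $\gamma(z) \in \cK_{F_w}$, as required.\end{proof}

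Take $x, y \in \cS_A(\ZZ_p)$ and choose $\gamma\in \cK$ as in the lemma. By (S$_1$) it is fixed by $G_v$, and so has an image $\gamma_v$ in $\widehat{k_v^\times}$.

Next let $\bar w$ be a place of $k^s$ above a point $w$ of $U$. By (S$_2$), the torsors that underlie $x$ and $y$ extend over the integers of $k_w^{\rm ur}$, as does the connected-\'etale sequence of $A[p^\infty]$. Hence $\xi_x$ and $\xi_y$ vanish on the inertia group of $\bar w$, and the values of $q$, $\alpha_x$, $\alpha_y$ and $c_{x,y}$ are units at $\bar w$. It follows that $\gamma$ is fixed by inertia, and that its valuation at $\bar w$ is an element $\ord_w(\gamma)$ of $\ZZ_p$ that depends only on $w$. For each $n$ one has $\ord_w(\gamma)\in p^n\ZZ_p$ for almost all $w$. Writing $\Fr_w$ for the image in $\Gamma_\Sigma$ of a uniformiser at $w$, we can therefore set
\[ h(x,y) := \rec_v(\gamma_v) + \sum_{w \in U}\ord_w(\gamma)\cdot\Fr_w \in \Gamma_\Sigma.\]
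Since $\gamma$ is unique modulo $\widehat{k^\times}$, the reciprocity law shows that this is well defined. We obtain a $\QQ_p$-bilinear pairing $h: S\times S \to \Gamma_{\Sigma,\QQ}$, and (\ref{q sym}) and (\ref{c def}) imply that
\begin{equation}\label{obvious} h(x,y) = h(y,x) \quad\text{and}\quad h(ex,y) = h(x,e^*y) \quad \text{for all } e \in E.\end{equation}

\begin{proposition}\label{height prop} The pairing $h$ has the following properties.
\begin{itemize}
\item[(i)] If $x_i, y_i \in S$ and $\sum_i h(x_i,y_i) = 0$, then $\sum_i c_{x_i,y_i}(g) = 0$ for all $g \in G_k$.
\item[(ii)] Let $F$ be a finite extension of $k$ in $K_\Sigma$, with group $\Delta$, and let $x,y \in \cS_A(\ZZ_p)$. If $x$ is the image under augmentation of an element of $\cS_A(\ZZ_p[\Delta])$, then $h(x,y)$ has trivial image in $\Delta$.
\item[(iii)] If $A$ has good reduction at $v$ and $\rho \in \Hom(\Gamma_\Sigma,\QQ_p)$, then the restriction of $\rho\circ h$ to $A(k)$ is, up to a fixed sign, the canonical $\rho$-pairing of Mazur and Tate \cite{mt} taken with respect to $\lambda$.
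\end{itemize}
\end{proposition}

\begin{proof} In claim (i) we are free to multiply by non-zero integers. We may thus assume that $\sum_i c_{x_i,y_i}$ is the coboundary of an element $\gamma$ of $\cK$. Since $\mathrm{Pic}(U)$ is finite, we may also assume, after subtracting an element of $\widehat{k^\times}$, that $\ord_w(\gamma) = 0$ for all $w \in U$, and then that $\rec_v(\gamma_v) = 0$. By (\ref{cft}), $\gamma_v$ is the image of an element of $\widehat{k^\times}$. As $\cK \to \cK_{k_v}$ is injective, $\gamma$ itself belongs to $\widehat{k^\times}$ and so is fixed by $G_k$. This proves claim (i).

To prove claim (ii) we apply Lemma \ref{coboundary} to the lift of $x$. We obtain an element $\sum_{\delta\in\Delta}\gamma_\delta\delta$ of $\cK[\Delta]$, and can compute $h(x,y)$ with $\gamma = \sum_\delta\gamma_\delta$. For $g \in G_v$ one has $g\gamma_\delta = \gamma_{g\delta}$, so $\gamma_v$ is a norm from the completion of $F$ at a place above $v$. For $w \in U$, the argument given before the definition of $h$ shows that $\ord_{\bar w}(\gamma_\delta)$ depends only on the coset of $\delta$ modulo the decomposition group of $w$. Thus $\ord_w(\gamma)$ is divisible by the order of $\Fr_w$ in $\Delta$. Every term in the definition of $h(x,y)$ is therefore trivial in $\Delta$.

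For claim (iii) it is enough to consider points $a,b\in A(k)$ that reduce to zero at $v$. Choose a lift $z\in J_b(k)$ of $a$, so that $z$ is a point of the Poincar\'e biextension. We can compute $h(a,b)$ with the element $\gamma(z) \in \cK$ constructed as in the proof of Lemma \ref{coboundary}. On the other hand, by \cite[\S1 and \S3]{mt}, the Mazur--Tate pairing is $\sum_{w\notin\Sigma}\rho(\rec_w(\sigma_w(z)))$. Here $\sigma_w(z)\in k_w^\times$ is, for $w \in U$, any element such that $\sigma_w(z)^{-1}z$ is integral at $w$, and $\sigma_v$ is the $k_v^\times$-equivariant extension of the unique splitting of the formal completion of the biextension.

Multiplying $z$ by $f \in k_w^\times$ changes $\gamma(z)$ by $f$, up to a fixed sign that we suppress, and $\gamma(z)$ is a unit at $w\in U$ if $z$ is integral there. Hence the terms at $w\in U$ agree. It remains to show that $\delta(a,b) := \gamma(z)-\sigma_v(z)$ vanishes in $\widehat{k_v^\times}$.

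For any finite extension $L/k_v$ and $a,b \in A^f(\fm_L)$ the same formula defines $\delta(a,b)\in\widehat{L^\times}$, if one takes $s_x$ and $s_y$ to be the unique choices fixed by $G_L$. This is compatible with extension of $L$, and functoriality gives $\delta(ma,mb) = m^2\delta(a,b)$ for $m \in \NN$. Now take $L = k_v^{1/p^n}$. Since Verschiebung is an isomorphism on $A^f$, one has $A^f(\fm_{k_v}) \subseteq p^nA^f(\fm_L)$. Hence $\delta(a,b) \in p^{2n}\widehat{L^\times} = p^n\widehat{k_v^\times}$ for every $n$, and so $\delta(a,b) = 0$.\end{proof}

\subsection{Kummer theory}\label{kummer section}

We write $\DD$ for the contravariant Dieudonn\'e functor from $p$-divisible groups over $U$, up to isogeny, to $F$-isocrystals on $U$. By Kedlaya \cite{kedlaya}, overconvergent $F$-isocrystals form a full subcategory of $F$-isocrystals. We use the following results.

\begin{itemize}
\item[(F$_1$)] The functor $\DD$ is fully faithful, and $\End(A[p^\infty])_\QQ = E$, both over $U$ and over $k$ (de Jong \cite{dj1} and \cite[Th. 2.6]{dj2}).
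\item[(F$_2$)] If $\cG$ has potentially semistable reduction, in the sense of \cite[Def. 2.2]{dj2}, at each point of $C\setminus U$, then $\DD(\cG)$ is overconvergent (Trihan \cite{trihan}; see also \cite[Th. 4.3]{dad2}).
\item[(F$_3$)] $\DD(A) := \DD(A[p^\infty])$ is a semisimple overconvergent $F$-isocrystal (P\'al \cite[Th. 1.2]{pal}).
\item[(F$_4$)] Let $\cN$ be a non-zero sub-$F$-isocrystal of an overconvergent $F$-isocrystal with constant slopes. Then $\cN$ and the smallest overconvergent subobject that contains $\cN$ have the same first step in their slope filtrations (D'Addezio \cite[Th. 1.2.2]{dad}; for curves see also Tsuzuki \cite{tsuzuki}).
\end{itemize}

Unit-root $F$-isocrystals on $U$ are anti-equivalent to $\QQ_p$-representations of $\pi_1(U)$ (Crew \cite{crew}). If $\cG$ is ordinary, then the unit-root subobject of $\DD(\cG)$ corresponds to $V(\cG) := T(\cG)_\QQ$. Hence (F$_4$) has the following consequence.

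\begin{itemize}
\item[(F$_5$)] If $\cG$ is ordinary, $\DD(\cG)$ is overconvergent and $W$ is a subrepresentation of $V(\cG)$, then $\DD(\cG)$ has an overconvergent subobject whose unit-root part corresponds to $V(\cG)/W$.
\end{itemize}

\begin{lemma}\label{etale lemma} If $z \in S$ and $\xi_z = 0$, then $f(z) = 0$ for every $f \in \Hom_E(S,V)$.\end{lemma}

\begin{proof} After scaling $z$, we may assume that it lies in $\cS_A(\ZZ_p)$ and comes from a point of $A(k_w)$ at every place $w$. Its torsors then extend uniquely over $U$, and so $\cE_z$ is an ordinary $p$-divisible group over $U$.

We first check that (F$_2$) applies to $\cE_z$. Let $w \notin U$. Over a finite separable extension $L$ of $k_w$ there is a Raynaud uniformisation $A = J/\Lambda$, where $\Lambda$ is a constant lattice and $J$ is an extension of an abelian variety $B$ with good reduction by a split torus $J_0$. Lifting the point of $A(k_w)$ to $J(L)$ identifies $\cE_z$ over $L$ with the $p$-divisible group of a $1$-motive $[\Lambda\oplus\ZZ \to J]$. Consider the filtration
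\[ J_0[p^\infty] \subseteq J[p^\infty] \subseteq \cE_z.\]
Its middle term extends over the integers of $L$. So does $\cE_z/J_0[p^\infty]$, which is attached to $[\Lambda\oplus\ZZ\to B]$. The map between these two extensions has multiplicative kernel and \'etale cokernel, and so $\cE_z$ is semistable over $L$.

Since $\xi_z = 0$, we can now apply (F$_5$) to the subrepresentation $\QQ_p s_z$ of $V(\cE_z) = V\oplus\QQ_p s_z$. The resulting subobject $\cN$ of $\DD(\cE_z)$ has trivial intersection with the unit-root subobject $\DD(\QQ_p/\ZZ_p)$. It therefore maps isomorphically onto an overconvergent subobject of $\DD(A)$, and this subobject contains the whole unit-root part of $\DD(A)$. By (F$_3$) and (F$_1$) it is the image of $\DD(\epsilon)$ for an idempotent $\epsilon\in E$, which must act as the identity on $V$. As $\DD(\epsilon)$ lifts to a map $\DD(A) \to \DD(\cE_z)$, the push-out of $\cE_z$ along $\epsilon$ splits up to isogeny. Hence $\epsilon z = 0$, and so $f(z) = \epsilon f(z) = f(\epsilon z) = 0$.\end{proof}

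We write $G_\infty$ for the kernel of the action of $G_k$ on $V$. Each $g \in G_\infty$ defines an element $f_g: x \mapsto \xi_x(g)$ of $\Hom_E(S,V)$, and $g \mapsto f_g$ is a homomorphism.

\begin{proposition}\label{kummer prop} The maps $f_g$, for $g \in G_\infty$, span $\Hom_E(S,V)$ over $\QQ_p$.\end{proposition}

\begin{proof} On applying (F$_5$), (F$_3$) and (F$_1$) to $A^n$, one finds that every subrepresentation of $V^n$ is the kernel of an idempotent of $\mathrm{M}_n(E)$. In particular $V$ is semisimple (as is also shown in \cite[Th. 1.1.2]{dad}). The Lie algebra of $G_k/G_\infty$ is therefore reductive and acts semisimply on $V$. It has no invariants in $V$, since the eigenvalues of Frobenius at a point of $U$ are Weil numbers of weight one. Its cohomology with coefficients in $V$ thus vanishes \cite[Th. 10]{hs}, and so $H^1(G_k/G_\infty,V) = 0$.

Now choose generators $z_1,\dots,z_n$ of $S$ and embed $\Hom_E(S,V)$ in $V^n$ by evaluation. The span $N$ of the maps $f_g$ is a subrepresentation of $V^n$, and so is the kernel of a matrix $(\epsilon_{ij}) \in \mathrm{M}_n(E)$. Set $z_i' := \sum_j\epsilon_{ij}z_j$. The cocycle $\xi_{z_i'}$ vanishes on $G_\infty$ and is therefore a coboundary. Since it also vanishes on $G_v$ and $V^{G_v} = 0$, it is zero. By Lemma \ref{etale lemma}, every $f \in \Hom_E(S,V)$ kills each $z_i'$, and this means that $f \in N$.\end{proof}

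\subsection{Linear relations between heights}

We regard $S$ also as a right $E$-module by means of $*$. Then $S\otimes_ES$ is the quotient of $S\otimes_{\QQ_p}S$ by the relations $ex\otimes y = x\otimes e^*y$. We call an element of $S\otimes_ES$ \textit{symmetric} if it is fixed by the involution $x\otimes y \mapsto y\otimes x$. The next result says that (\ref{obvious}) accounts for all linear relations between heights.

\begin{theorem}\label{height theorem} Assume that $A$ is ordinary at $v$ and that $V^{G_v}=0$.
\begin{itemize}
\item[(i)] The map $h: S\otimes_ES \to \Gamma_{\Sigma,\QQ}$ is injective on symmetric elements.
\item[(ii)] Every symmetric bilinear form $\beta: S\times S \to \QQ_p$ with $\beta(ex,y) = \beta(x,e^*y)$ for all $e \in E$ is equal to $\rho\circ h$ for some $\rho \in \Hom(\Gamma_\Sigma,\QQ_p)$.
\end{itemize}
\end{theorem}

\begin{proof} Claim (ii) is the dual of claim (i). To prove claim (i), we fix a symmetric element $u = \sum_ix_i\otimes y_i$ with $h(u) = 0$. By Proposition \ref{height prop}(i), the function $\sum_ic_{x_i,y_i}$ is identically zero. For $g \in G_\infty$ and $m \in \ZZ$, its value at $g^m$ is, by the symmetry of $u$,
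\[ 2m\sum_i\alpha_{x_i}(f_g(y_i)) + m^2\sum_iq(f_g(x_i),f_g(y_i)).\]
The coefficient of $m$ must vanish, and it is linear in $f_g$. Proposition \ref{kummer prop} therefore implies that
\begin{equation}\label{linear} \sum_i\alpha_{x_i}(f(y_i)) = 0 \quad\text{for all } f \in \Hom_E(S,V).\end{equation}

Consider the $E$-submodule $S_0 := \{z \in S: \alpha_z = 0\}$. For $\ell \in \Hom_E(S,E)$ and $a \in V$ we apply (\ref{linear}) to the map $f(y) = \ell(y)a$. This shows that the element $(1\otimes\ell)(u) = \sum_i\ell(y_i)^*x_i$ belongs to $S_0$. Since $E$ is semisimple, it follows that $u \in S_0\otimes_ES$ and hence, by symmetry, that $u \in S_0\otimes_ES_0$. Let $e$ be the smallest central idempotent of $E$ that acts as the identity on $S_0$. It is now enough to prove that $ee^* = 0$, since this implies that $S_0\otimes_ES_0 = 0$.

We first note that $eV$ is a faithful $eE$-module. Indeed, if $e'$ is a non-zero central idempotent of $eE$, then there is a non-zero $z$ in $e'S_0$. As $\alpha_z = 0$, the cocycle $\xi_z$ is non-zero, and it takes values in $e'V$.

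Next, for $z \in S_0$ the relation (\ref{pair}) gives $q(\xi_z(g),V) = 0$ for all $g$. By Proposition \ref{kummer prop} one therefore has $q(f(z),V) = 0$ for all $f \in \Hom_E(S,V)$. The elements $f(z)$ span $eV$, and so $q(eV,V) = 0$. This means that, up to isogeny, the endomorphism $e$ of the \'etale quotient of $A[p^\infty]$ lifts to a homomorphism from that quotient to $A[p^\infty]$. The lift exists over $k^s$ and is unique, so it is defined over $k$. By (F$_1$) it gives an element $e_1$ of $E$ that acts on $V$ as $e$ and kills $A[p^\infty]^0$. The second property says that $e_1^*V = 0$.

Since $eV$ is faithful, we deduce that $ee_1^* = 0$ and hence that $e_1e^* = 0$. Thus $ee^*V = e_1e^*V = 0$, and a second use of faithfulness gives $ee^* = 0$.\end{proof}

For a profinite group $\Gamma$ we give $\Hom(\Gamma,\ZZ_p)$ the $p$-adic topology. We say that a property holds for \textit{generic} $\rho\in\Hom(\Gamma,\ZZ_p)$ if it holds on a dense open subset.

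\begin{corollary}\label{schneider cor} Let $A$ have good ordinary reduction at $v$ and let $\infty$ be any other place of $k$. Then the Mazur--Tate $\rho$-pairing on $\QQ_p\otimes A(k)$ is non-degenerate for generic $\rho\in\Hom(\Gamma_{\{\infty\}},\ZZ_p)$.\end{corollary}

\begin{proof} We take $\Sigma$ to contain $\infty$. The N\'eron--Tate pairing attached to $\lambda$, divided by $\log p$, has rational values and is non-degenerate on $A(k)_\QQ$. Extending it by zero on an $E$-stable complement to $\QQ_p\otimes A(k)$ in $S$ gives a form $\beta$ as in Theorem \ref{height theorem}(ii). By Proposition \ref{height prop}(iii), there is therefore some $\rho_0 \in \Hom(\Gamma_{\{\infty\}},\ZZ_p)$ whose pairing is non-degenerate. The Mazur--Tate pairing depends linearly and continuously on $\rho$. Non-degeneracy is thus an open condition and, for any $\rho$, it holds for $\rho + t\rho_0$ for all but finitely many $t \in \ZZ_p$.\end{proof}

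\section{Selmer groups over cyclotomic towers}

In this section we apply Theorem \ref{height theorem} to Iwasawa theory. We no longer assume that $V^{G_v}$ vanishes. We write $N^\vee$ for the Pontryagin dual of $N$ and identify an algebraic closure $\QQ_p^c$ of $\QQ_p$ with $\mathbb{C}$.

\subsection{Towers and their Iwasawa algebras}\label{tower section}

We fix a place $\infty\neq v$ and an abelian extension $K$ of $k$ that is a finite extension of $K_{\{\infty\}}$, and we set $\Gamma := \Gal(K/k)$. The Carlitz--Hayes cyclotomic extensions of \cite{abbl} and the Drinfeld modular towers of \cite{bp} are of this form.

For $n\geq 1$ set $\cU^n := 1+\fm_{k_v}^n$. By (\ref{cft}), the reciprocity map identifies $\cU^1 \cong \ZZ_p^\NN$ with an open subgroup of $\Gamma$. The \textit{$n$-th layer} $K_n$ of $K/k$ is the fixed field of $\cU^n$. For the Carlitz tower it is the field generated by the $v^n$-torsion of the Carlitz module.

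The torsion subgroup $G$ of $\Gamma$ is finite, and we fix a decomposition $\Gamma = \Gamma_0\times G$ with $\Gamma_0\cong\ZZ_p^\NN$. We set
\[ K' := K^G,\quad k' := K^{\Gamma_0} \quad\text{and}\quad R := \ZZ_p[[\Gamma_0]],\]
so that $\ZZ_p[[\Gamma]] = R[G]$. The field $K'$ is contained in $K_{\{\infty\}}$, which is finite over it. A basis $\{\gamma_i\}_{i\in\NN}$ of $\Gamma_0$ identifies $R$ with $\varprojlim_n\ZZ_p[[X_1,\dots,X_n]]$, where $X_i = \gamma_i-1$. In particular, $R$ is a compact local domain.

\subsection{Torsion and non-vanishing results}

\subsubsection{Statement of the main results}

\begin{theorem}\label{main result} Let $A$ be an abelian variety over $k$ that is ordinary at $v$.
\begin{itemize}
\item[(i)] $\Sel(A/K)^\vee$ is a subquotient of a finitely generated torsion $R$-module.
\item[(ii)] There is a non-zero element $\theta$ of $R$ that annihilates $\Sel(A/F)$ for every field $F$ with $k \subseteq F\subseteq K$.
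\item[(iii)] There is an integer $d$ such that, for every finite extension $F$ of $k$ in $K$, each character of $\Gal(F/k)$ has multiplicity at most $d$ in $\QQ_p^c\otimes_{\QQ_p} S(A/F)$.
\end{itemize}
\end{theorem}

For a character $\chi$ of $\Gamma$ of finite order we write $L(A,\chi,s)$ for the twisted Hasse--Weil $L$-function. For non-zero $\rho \in \Hom(\Gamma,\ZZ_p)$ we write $k_\rho$ for the $\ZZ_p$-extension of $k$ fixed by $\ker(\rho)$.

\begin{corollary}\label{main cor} Let $A$ be an abelian variety over $k$ that is ordinary at $v$.
\begin{itemize}
\item[(i)] The number of characters $\chi$ of $\Gal(K_n/k)$ with $L(A,\chi,1) = 0$ is $O([K_n:k]/n)$. The same bound holds for the corank of $\Sel(A/K_n)$, and hence for the rank of $A(K_n)$.
\item[(ii)] For generic $\rho\in \Hom(\Gamma,\ZZ_p)$, the module $\Sel(A/k_\rho)^\vee$ is finitely generated and torsion over $\ZZ_p[[\Gal(k_\rho/k)]]$, the group $A(k_\rho)$ has finite rank, and $L(A,\chi,1)\neq 0$ for all but finitely many characters $\chi$ of $\Gal(k_\rho/k)$ of finite order.
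\end{itemize}
\end{corollary}

The implied constants depend only on $A$ and $K/k$.

\subsubsection{Preliminaries on $L$-functions} The next result is a consequence of the work of Kato and Trihan. It holds for every abelian variety $A$ over $k$, with $E$ and $*$ defined as in \S\ref{height section}.

\begin{proposition}\label{kt prop} Set $S^c := \QQ_p^c\otimes_{\QQ_p}S(A/k)$.
\begin{itemize}
\item[(i)] If $e$ is an idempotent of $\QQ_p^c\otimes_{\QQ_p}E$, then $eS^c \neq 0$ if and only if $e^*S^c\neq 0$.
\item[(ii)] If $F/k$ is finite and abelian, then a character $\chi$ of $\Gal(F/k)$ occurs in $\QQ_p^c\otimes_{\QQ_p}S(A/F)$ if and only if $L(A,\chi,1) = 0$.
\end{itemize}
\end{proposition}

\begin{proof} Let $U\subset C$ be a dense affine open set over which $A$ has good reduction. Set $\mathcal{D} := \DD(A^t)$ and $H^i := H^i_{{\rm rig},c}(U,\mathcal{D})$, and write $\Phi$ for the $\QQ_p$-linear Frobenius on $H^i$. The comparison of flat and rigid cohomology in \cite{kt} (see, in particular, \S3.5 there) gives an isomorphism, functorial in $A$,
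\[ S(A/k) \cong \ker(1-p^{-1}\Phi \mid H^1).\]
After extending scalars to $\QQ_p^c$, the trace formula \cite{els} gives
\[ L(e\mathcal{D},s) = \det(1-p^{-s}\Phi\mid eH^1)/\det(1-p^{-s}\Phi\mid eH^2).\]
Since $\mathcal{D}$ is pure of weight one, the zeros of the denominator lie on the line $\mathrm{Re}(s) = 3/2$. Hence $eS^c\neq 0$ if and only if $L(e\mathcal{D},1) = 0$.

The polarisation puts $e\mathcal{D}$ and $e^*\mathcal{D}$ in duality. Thus, if the Frobenius eigenvalues of $e\mathcal{D}$ at a point $w$ are $\pi_j$, then those of $e^*\mathcal{D}$ are $\mathrm{N}w/\pi_j = \overline{\pi_j}$. The values $L(e\mathcal{D},1)$ and $L(e^*\mathcal{D},1)$ are therefore complex conjugate, and claim (i) follows.

For claim (ii) we apply the same criterion to the Weil restriction $\mathrm{Res}_{F/k}A_F$ and the idempotent of $\chi$. The resulting $L$-function agrees with $L(A,\chi^{\pm1},s)$ up to finitely many Euler factors, none of which has a zero or a pole at $s=1$. The sign is immaterial, by complex conjugation.\end{proof}

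\subsubsection{The proof of Theorem \ref{main result}}

Every finite discrete $R$-module is, via $\Gal(K'/k) = \Gamma_0$, a $G_k$-module that is unramified outside $v$. We define a compact $R$-module by setting
\[ Y_A := \cS_A(R^\vee)^\vee.\]
Since $\cS_A$ is $R$-linear and left exact, there is for every finite discrete $R$-module $M$ a functorial identification
\begin{equation}\label{represent} \cS_A(M) = \Hom_R(Y_A,M),\end{equation}
where homomorphisms are continuous. (This is clear if $M$ is the dual of a finite quotient of $R$, and any $M$ is the kernel of a map between finite sums of such modules.) The identification extends to inverse limits. As $\cS_A(\FF_p)$ is finite, the topological form of Nakayama's Lemma implies that $Y_A$ is finitely generated.

\begin{proposition}\label{torsion prop} If $A$ is ordinary at $v$, then the $R$-module $Y_A$ is torsion.\end{proposition}

\begin{proof} If not, then there is a non-zero $R$-linear map $\phi: Y_A \to R$. It is continuous because $Y_A$ is compact and finitely generated. We shall use $\phi$ to construct a non-zero universal norm for a twist of $A$, and then contradict Theorem \ref{height theorem}.

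Choose $N \in \NN$ that annihilates both the image in $\mathrm{Aut}(V)$ of the inertia subgroup of $G_v$ and the finite image of $G_k$ in the automorphism group of $\End_{k^s}(A)$. Choose also an element $\sigma$ of that inertia subgroup with non-trivial image in $\Gamma_0$. As $R$ is a domain, one has $(\sigma^{2N}-1)\phi(Y_A)\neq 0$. Characters of finite order separate the elements of $R$, and so there is a character $\chi$ of $\Gamma_0$ of $p$-power order such that
\[ \chi\circ\phi\neq 0 \quad\text{and}\quad \zeta^2 \neq 1, \quad\text{where } \zeta := \chi(\sigma)^N.\]

Let $G_k$ act through $\chi$ on the ring $\cO := \ZZ[\chi]$, and let $B := A\otimes\cO$ be the corresponding twist of a power of $A$ (see \cite{mrs}). Then $B$ is ordinary at $v$, and $\cS_B(M) = \cS_A(\cO\otimes M)$ for all $M$. The element $\sigma^N$ acts on $V\otimes\cO$ as multiplication by $\zeta$, so $B$ satisfies the hypotheses of Theorem \ref{height theorem}. In the rest of this proof, $S$, $E$, $\Sigma$ and $h$ refer to $B$. We take $\Sigma$ to contain $\infty$, and we use a polarisation of $B$ that is invariant under the roots of unity in $\cO$.

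By (\ref{represent}), the map $x := \chi\circ\phi$ is a non-zero element of $\cS_A(\cO\otimes\ZZ_p) = \cS_B(\ZZ_p)\subseteq S$. Let $F$ be a finite extension of $k$ in $K'\cap K_\Sigma$, with group $\Delta$. The composite of $\phi$ with the map
\[ R \to \cO\otimes\ZZ_p[\Delta],\qquad g \mapsto \chi(g)\otimes g|_F \quad (g \in \Gamma_0),\]
is an element of $\cS_B(\ZZ_p[\Delta])$ that lifts $x$. By Proposition \ref{height prop}(ii), it follows that $h(x,y)$ lies in the finite group $\Gal(K_\Sigma/K'\cap K_\Sigma)$ for all $y\in \cS_B(\ZZ_p)$. Theorem \ref{height theorem}(i) therefore implies that
\begin{equation}\label{sym zero} x\otimes y + y\otimes x = 0 \ \text{ in } S\otimes_ES, \quad\text{for all } y \in S.\end{equation}

Now $\End_k(B)$ consists of the $G_k$-invariants of $\End_{k^s}(A)\otimes\End_\ZZ(\cO)$, and $\sigma^N$ acts on this ring as conjugation by $\zeta$. Hence $\zeta$ is central in $E$, and $Z := 1\otimes\zeta$ is a well-defined automorphism of $S\otimes_ES$. Since $\zeta^* = \zeta^{-1}$, replacing $y$ by $\zeta y$ in (\ref{sym zero}) gives
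\[ 0 = Z(x\otimes y) + Z^{-1}(y\otimes x) = (Z-Z^{-1})(x\otimes y).\]
But $\zeta-\zeta^{-1}$ is a non-zero element of the field $\cO_\QQ$, and so $x\otimes y = 0$ for all $y \in S$.

Finally, choose a primitive central idempotent $e$ of $E$ with $ex \neq 0$. By Proposition \ref{kt prop}(i) one has $e^*S\neq 0$. The right module generated by $ex$ and the left module $e^*S$ are thus non-zero modules over the same simple algebra $e^*E$, and their tensor product is a non-zero subspace of $S\otimes_ES$. This subspace is spanned by elements of the form $x\otimes y$, which is a contradiction.\end{proof}

To deduce Theorem \ref{main result}, we apply this result to $A' := \mathrm{Res}_{k'/k}A_{k'}$, which is again ordinary at $v$. Suppose that $Y_{A'}$ is generated by $d$ elements and killed by $\theta_0\neq 0$, and write $\#$ for the involution of $R$ that inverts the elements of $\Gamma_0$.

Let $F'$ be a finite extension of $k$ in $K'$, with group $\Delta$. By Lemma \ref{selmer lemma}(ii) and (\ref{represent}), the group $\Sel(A/k'F') = \Sel(A'/F')$ is a subquotient of $\Hom_R(Y_{A'},(\QQ_p/\ZZ_p)[\Delta])$. This respects the action of $R$, up to the twist by $\#$ that is inherent in Shapiro's Lemma. Claim (i) follows on passing to the limit over $F'$ and dualising. We also see that $\theta_0\theta_0^\#$ kills $\Sel(A/k'F')$, and that claim (iii) holds for the fields $k'F'$.

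For any finite extension $F$ of $k$ in $K$, the field $k'F$ is of the form $k'F'$, and the kernel of $\Sel(A/F) \to \Sel(A/k'F)$ is killed by $|G|$. Claim (iii) follows, and so does claim (ii), with $\theta := |G|\theta_0\theta_0^\#$, first for finite $F/k$ and then in the limit. This proves Theorem \ref{main result}.

\subsubsection{The proof of Corollary \ref{main cor}}

If a character $\chi$ occurs in $\QQ_p^c\otimes_{\QQ_p}S(A/F)$, then $\chi(\theta) = 0$. In view of Proposition \ref{kt prop}(ii) and Theorem \ref{main result}(iii), the assertions about $L$-values and ranks therefore reduce to counting the characters that kill $\theta$.

To prove claim (i), we note that $\ZZ_p[[\Gamma]]$ is free of finite rank over the domain $\ZZ_p[[\cU^1]]$. The determinant of multiplication by $\theta$ is non-zero and is a multiple of $\theta$. On dividing it by a power of $p$, we obtain an element $\theta_1$ of $\ZZ_p[[\cU^1]]$ that is non-zero modulo $p$ and is killed by every character that kills $\theta$. Set $\Delta_n := \cU^1/\cU^n$. The number of characters of $\Delta_n$ that kill $\theta_1$ is the $\ZZ_p$-rank of $\ZZ_p[\Delta_n]/(\theta_1)$. It is thus enough to show that
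\begin{equation}\label{count} \dim_{\FF_p}\FF_p[\Delta_n]/(\theta_1) = O(|\Delta_n|/n).\end{equation}

Fix a uniformiser $t$ of $k_v$. The group $\cU^1$ has a basis $\{u_j\}_{j\in\NN}$ that consists of the elements $1+\omega t^i$, where $i$ is prime to $p$ and $\omega$ runs over an $\FF_p$-basis of the residue field. Write $i_j$ for the exponent that occurs in $u_j$, and $N_j$ for the least power of $p$ with $i_jN_j\geq n$. Setting $Z_j := u_j-1$, one has
\[ \FF_p[\Delta_n] = \FF_p[Z_1,Z_2,\dots]/(Z_1^{N_1},Z_2^{N_2},\dots).\]
We compare two monomials by the exponent of the last variable in which they differ. This is a well-ordering that is compatible with multiplication. Let $Z^a = \prod_jZ_j^{a_j}$ be the least monomial that occurs in $\theta_1$ modulo $p$; it does not depend on $n$. The products $Z^b\theta_1$ for which $Z^{a+b}$ is non-zero in $\FF_p[\Delta_n]$ have distinct least monomials, and so are linearly independent. The left hand side of (\ref{count}) is therefore at most the number of non-zero monomials that are not divisible by $Z^a$. This number is at most
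\[ |\Delta_n|\sum_j \frac{a_j}{N_j} \leq \frac{|\Delta_n|}{n}\sum_j a_ji_j,\]
and claim (i) follows.

Turning to claim (ii), let $P$ be the non-zero homogeneous component of $\theta$ of least degree $r$ in the variables $X_i$. For $\rho\in\Hom(\Gamma,\ZZ_p)$, the ring homomorphism $R \to \ZZ_p[[X]]$ with $g\mapsto(1+X)^{\rho(g)}$ sends $\theta$ to
\[ P(\rho(\gamma_1),\rho(\gamma_2),\dots)\cdot X^r \pmod{X^{r+1}}.\]
The coefficient converges since $\rho(\gamma_i)\to 0$. As a function of $\rho$ it is continuous, polynomial on every line and not identically zero. Hence, for generic $\rho$, the image of $\theta$ in $\ZZ_p[[\Gal(k_\rho/k)]]$ is non-zero. This image annihilates $\Sel(A/k_\rho)$ and, by the Weierstrass Preparation Theorem, is killed by only finitely many characters. Lastly, $\Sel(A/k_\rho)^\vee$ is finitely generated because, by Lemma \ref{selmer lemma}(ii), it is up to $\#$ a subquotient of the Noetherian module $\ZZ_p[[\Gal(k_\rho/k)]]\otimes_RY_A$. This proves Corollary \ref{main cor}.

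\begin{remark} The ring $R$ is a unique factorisation domain (see \cite[\S3.1]{bdl}). By Theorem \ref{main result}(i), the localisation of $\Sel(A/K)^\vee$ at a prime $\mathfrak{p}$ of height one has finite length $l_\mathfrak{p}$, and $l_\mathfrak{p} = 0$ for almost all $\mathfrak{p}$. Hence $\prod_\mathfrak{p}\mathfrak{p}^{l_\mathfrak{p}}$ is a non-zero principal ideal. For finitely presented modules this product is the characteristic ideal of \cite{bdl}. We do not claim that $\Sel(A/K)^\vee$ is itself finitely presented.\end{remark}

\begin{remark} For a semistable elliptic curve $A$ and a $\ZZ_p^d$-extension $L/k$ that ramifies only at finitely many ordinary places, Tan's $p$-adic $L$-function is non-zero if and only if $\Sel(A/L)^\vee$ is torsion (see \cite[Prop. 1.1.2]{tan3} and \cite[\S1.1]{ttt}). Corollary \ref{main cor}(ii) therefore shows that, for $L = k_\rho$ with $\rho$ generic, both sides of the main conjecture considered in \cite{ttt} are non-zero.\end{remark}

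\begin{remark} In Corollary \ref{schneider cor} one cannot replace `generic' by `every non-zero'. Indeed, $\Hom(\Gamma_{\{\infty\}},\ZZ_p)$ has infinite rank, and so the pairing vanishes identically for infinitely many independent $\rho$. Theorem \ref{height theorem}(ii) shows that every form compatible with (\ref{obvious}) occurs.\end{remark}

\end{document}
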